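# Equigeneric families on K3 and abelian surfaces: the sharp genus bound for nodality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dedieu and Sernesi conjectured that the general member of a maximal family of curves of geometric genus $g$ is nodal, on a K3 surface if $g\ge1$ and on an abelian surface if $g\ge 3$. We prove this for $g\ge5$, on every such surface and in every class, and we disprove it in each remaining genus. In genus 4 we classify the exceptions: they all come from one family on the square of the elliptic curve with $j=0$. We also show that no bound on the genus suffices for Enriques surfaces.

## 1. Introduction

Surfaces are complex and projective. For a smooth surface $X$ and $\xi\in \mathrm{NS}(X)$, let $V^\xi_g$ be the locus of integral curves of class $\xi$ and geometric genus $g$. A *maximal family of genus $g$* is an irreducible component of some $V_g^\xi$.

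Conjecture C of Dedieu and Sernesi [DS] predicts that the general member of a maximal family is nodal if $X$ is K3 and $g\ge1$, or if $X$ is abelian and $g\ge3$.

### Previous results

- Dedieu and Sernesi [DS, Theorem B] proved that the general member is immersed, and that it is nodal if its normalization has no $g^1_3$. They proved nodality in the primitive class of a very general K3 surface of genus $p$ when $g>p/2$. On Enriques surfaces they proved it when the normalization has Clifford index at least 5.
- Knutsen, Lelli-Chiesa and Mongardi [KLM, Theorem 1.3 and Remark 5.6] proved the conjecture for $g\ge5$ in the primitive class of a general polarized abelian or K3 surface.
- Chen [Ch] proved it for all $g$ in the primitive class of a general polarized K3 surface.
- Dedieu [De] observed that it holds in $|L|$ when $L$ is very ample and $(2p_a(L)-2g-1)$-spanned.

For related work on general abelian surfaces, see [KL] (singularities in genus 2) and [Za] (components in primitive classes).

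### New results

We make no assumption on the surface, the class or the gonality.

Put $\zeta=e^{\pi i/3}$ and $A_0=(\mathbf C/\mathbf Z[\zeta])^2$. The four elliptic curves
$$\Gamma_1=\{z_1=0\},\quad \Gamma_2=\{z_2=0\},\quad \Gamma_3=\{z_1=z_2\},\quad \Gamma_4=\{z_1=\zeta z_2\}$$
form a configuration studied by Hirzebruch [Hz]. In §4 we construct a net of genus 4 curves in $|\sum\Gamma_i|$ with a triple point at the origin. Their translates form a four-dimensional family $\mathcal H$.

**Theorem 1.** *Let $X$ be any K3 or abelian surface, and let $C$ be the general member of a maximal family $V$ of genus $g$ on $X$.*

1. *If $g\ge5$, then $C$ is nodal.*
2. *If $g=4$, then $C$ is nodal unless $V$ is the closure of the image of $\mathcal H$ under a dominant rational map $A_0\dashrightarrow X$. Conversely, every such map gives a maximal family of genus 4 whose general member has an ordinary triple point.*
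3. *If $g=3$, then all singular points of $C$ are ordinary, of multiplicity at most 4.*

A surface dominated by $A_0$ has transcendental lattice of rank at most 2. This gives the following.

**Corollary.** *On a K3 surface of Picard number at most 19, or an abelian surface not isogenous to $A_0$, every integral curve of geometric genus $g\ge4$ deforms to a nodal curve of the same geometric genus.*

**Theorem 2.** *There are maximal families with non-nodal general member:*

1. *of genus 3 on every abelian surface, and of genera 2 and 3 on every projective Kummer surface;*
2. *of genus 1 on the Fermat quartic surface;*
3. *of every even genus $g\ge2$ on one explicit Enriques surface.*

Theorem 1(2) applies to $A_0$ and to its Kummer surface. So, for K3 and for abelian surfaces, **Conjecture C holds in genus $g$ if and only if $g\ge5$**. Theorem 2(3) shows that the Clifford index hypothesis of [DS] for Enriques surfaces cannot be replaced by a bound on the genus. We do not decide nodality for $g\le3$ in non-primitive classes on a very general K3 surface.

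The first-order argument of [DS] shows that a persistent tangency or triple point produces a $g^1_2$ or a $g^1_3$. We go further by taking the trace of the symplectic form along this pencil, in the manner of Mumford [Mu]. In genus 4 we integrate a system of commuting vector fields, in the spirit of twistor constructions [Ht].

## 2. Set-up

We use three known facts.

- **(F1)** If $K_X$ is numerically trivial, a family of integral curves of geometric genus $g$ on $X$ has dimension at most $g$. Indeed the dimension is at most $h^0(K_{\bar C}\otimes\varphi^*K_X^{-1})$, where $\varphi:\bar C\to X$ is the normalization of a general member [DS, §3.1].
- **(F2)** On a K3 or abelian surface, a maximal family of genus $g\ge2$ has dimension $g$, and its general member is immersed [DS, §4.2]; see also [Ch, §1].
- **(F3)** Over a dense open subset, an equigeneric family is equisingular and has a simultaneous normalization (Teissier; see [DS, §1.1]).

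Let $X$ be K3 or abelian, with symplectic form $\sigma$. Let $V$ be a maximal family of genus $g\ge3$. Take a small ball $B\subset V$ around a general point, meeting no other component. We shrink $B$ freely.

We have a smooth family $\pi:\mathcal C\to B$ and a map $\Phi:\mathcal C\to X$. Its restrictions $\varphi_b:C_b\to X$ are immersions, birational onto their images. We write $K$ for $K_{C_b}$.

Put $\Omega=\Phi^*\sigma$. For $v\in T_bB$ define
$$\omega_v=\Omega(\,\cdot\,,\tilde v)|_{C_b}\in H^0(K),$$
where $\tilde v$ is any local lift of $v$. This is the normal field of the deformation $v$, under the isomorphism $N_{\varphi_b}\cong K$ given by $\sigma$. The map $v\mapsto\omega_v$ is injective, so by (F2) it identifies $T_bB$ with $H^0(K)$.

We have $\omega_v(c)=0$ exactly when $d\Phi(\tilde v)$ is tangent to the branch at $c$. This has two consequences.

- **(P1)** The vector $v$ lifts to $\ker d\Phi_c$ if and only if $\omega_v(c)=0$, and the lift is then unique. Since $|K|$ has no base point, $\Phi$ is a submersion and $\ker d\Phi=\ker\Omega$.
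- **(P2)** If $\omega_{v_1}(c)=\omega_{v_2}(c)=0$, then $\Omega(\tilde v_1,\tilde v_2)=0$ for all lifts at $c$.

By (F3), a singular point of the curves is given by a holomorphic map $x:B\to X$. Its branches are given by disjoint sections $p_i$ of $\pi$ with $\Phi\circ p_i=x$.

Choose local coordinates $(z,y)$ on $X$ such that $\sigma=dz\wedge dy$ and the branches are graphs over $z$. With $x=(x_1,x_2)$ and $u=z-x_1$, the $i$-th branch is
$$y=y_i(z,b)=x_2+s_iu+\kappa_iu^2+O(u^3).$$
Near $p_i$ we use $(z,b)$ as coordinates on $\mathcal C$. There $\omega_v=(vy_i)\,dz$. Hence
$$\omega_v(p_i)=(vx_2-s_i\,vx_1)\,dz,\tag{1}$$
$$\omega_v=\big((vs_i)u+(v\kappa_i)u^2+O(u^3)\big)\,dz\quad\text{if }dx(v)=0.\tag{2}$$

## 3. Tangencies and triple points

**Proposition 3.** *If $g\ge3$, no two branches are tangent.*

*Proof.* Suppose $s_1=s_2$ on $B$. By (1), $h^0(K-p_1-p_2)=g-1$. So every $C_b$ is hyperelliptic, and $p_2=\iota\circ p_1$ for the relative hyperelliptic involution $\iota$. In particular $p_1$ is not a Weierstrass point.

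Since $\iota^*\omega_v=-\omega_v$, the contraction of $\Omega+\iota^*\Omega$ with any vertical vector is zero. The fibres of $\pi$ are compact, so this form is pulled back from $B$. Restricting it to $p_1$ gives
$$\Omega+\iota^*\Omega=2\pi^*x^*\sigma .$$
By (P2), every hyperplane $H^0(K-c)=H^0(K-\iota c)$ is isotropic for $x^*\sigma$.

If $x^*\sigma$ were nonzero at $b$, it would have rank 2. Its kernel, of dimension $g-2>0$, would then lie in every isotropic hyperplane. This is impossible because $\bigcap_cH^0(K-c)=0$. Hence $\iota^*\Omega=-\Omega$.

So $\iota$ preserves $\ker d\Phi$. Near $p_1$ we can therefore write $\Phi\circ\iota=j\circ\Phi$, where $j$ is a local holomorphic map of $X$ satisfying
$$j^*\sigma=-\sigma,\qquad j(x(b))=x(b).$$
The map $j$ sends the first branch to the second. So their common tangent $\Lambda_b$ is an eigenline of $dj_{x(b)}$.

All vectors $dx(v)$ are fixed by $dj_{x(b)}$. By (1), some of them lie outside $\Lambda_b$. Since $\det dj_{x(b)}=-1$, the eigenvalue on $\Lambda_b$ is $-1$, and it is simple. The eigenline of a simple eigenvalue depends holomorphically on the matrix. Thus $s_1(b)$ is a holomorphic function of $x(b)$.

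Now suppose $\omega_v(p_1)=0$. Then $dx(v)$ lies in $\Lambda_b$ and is fixed by $dj$, so $dx(v)=0$. Therefore $vs_1=0$, and by (2) the form $\omega_v$ vanishes twice at $p_1$. So $p_1$ is a Weierstrass point, a contradiction. ∎

**Proposition 4.** *Suppose $g\ge3$ and three branches $p_1,p_2,p_3$ pass through $x$. Put $D=p_1+p_2+p_3$. Then $|D|$ is a base point free pencil, $x$ is a submersion, and $\ker dx=H^0(K-D)$. Moreover, either $g=3$, or $g=4$ and $2D\sim K$.*

*Proof.* The slopes $s_i$ are distinct by Proposition 3. By (1),
$$H^0(K-p_i-p_j)=\ker dx=H^0(K-D)\qquad(i\ne j).$$
Riemann–Roch gives $h^0(D)=h^0(D-p_k)+1$ for each $k$. So $|D|$ is base point free.

A hyperelliptic curve of genus at least 3 has no base point free series of degree 3. Thus $C_b$ is not hyperelliptic, $h^0(D)=2$, and $dx$ has rank 2. The form $x^*\sigma$ has rank 2 and kernel $H^0(K-D)$.

The pencils define a finite map $\mathcal C\to\mathbf P^1\times B$ of degree 3, with $D$ lying over $\infty$. The trace of $\Omega$ is a holomorphic 2-form on $\mathbf P^1\times B$, so it is pulled back from $B$. Restricting to $\{\infty\}\times B$ shows that it equals $3x^*\sigma$.

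Let $D_t$ be another reduced member of $|D|$. Restrict the trace to $\{t\}\times B$ and apply (P2). We find that $H^0(K-D_t)$ is isotropic for $x^*\sigma$. Its image in $H^0(K)/H^0(K-D)$ therefore has dimension at most 1. Hence
$$h^0(K-2D)=h^0(K-D-D_t)\ge g-3,\qquad\text{that is,}\qquad h^0(2D)\ge4 .$$
If $g\ge4$, then $2D$ is special and attains equality in Clifford's theorem. As $C_b$ is not hyperelliptic, $2D\sim K$ and $g=4$. ∎

**Proof of Theorem 1(1) and (3).** By (F2) and Proposition 3, all singular points are ordinary. By Proposition 4 they are nodes if $g\ge5$.

Suppose a point has multiplicity at least 3. By (1), a fourth or further branch gives a base point of $|K-D|$. If $g=3$, this system has degree 1, so the multiplicity is at most 4. If $g=4$, it equals $|D|$, so the multiplicity is exactly 3. ∎

## 4. The examples

**Lemma 5.** *Let $\mathcal W$ be an irreducible, translation invariant, $g$-dimensional family of integral curves of genus $g\ge2$ on an abelian surface $A$. Let $h:A\dashrightarrow X$ be a dominant map to a K3 or abelian surface. Then $h$ is defined along the general member of $\mathcal W$ and maps it birationally onto its image. These images are dense in a maximal family $h_*\mathcal W$ of genus $g$.*

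*Proof.* A general translate avoids the finitely many indeterminacy points. Since $h$ is generically finite, the images form a $g$-dimensional family of curves, of some genus $g'\le g$. By (F1), $g'=g$ and the family is dense in a maximal one. Birationality follows from Riemann–Hurwitz. ∎

### Genus 4

The elements $\zeta$ and $1-\zeta$ are units of $\mathbf Z[\zeta]$. So the curves $\Gamma_i\subset A_0$ meet pairwise only at $0$, and transversally. Thus $L=\mathcal O(\sum\Gamma_i)$ has $L^2=12$ and arithmetic genus 7. Let $\theta\in H^0(L)$ have divisor $\sum\Gamma_i$.

Let $Z$ be the Weierstrass zeta function of the lattice $\mathbf Z[\zeta]$. Its quasi-periods are additive, so
$$f_1=Z(z_1)-Z(z_2)-Z(z_1-z_2),\qquad f_2=f_1(z_1,\zeta z_2)$$
are rational functions on $A_0$. Their polar divisors are $\Gamma_1+\Gamma_2+\Gamma_3$ and $\Gamma_1+\Gamma_2+\Gamma_4$. Hence the net $\langle\theta,\theta f_1,\theta f_2\rangle$ has no base point other than $0$.

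At $0$ the section $\theta$ vanishes to order 4. Up to nonzero constants, the leading terms of $\theta f_1$ and $\theta f_2$ are
$$(z_1-\zeta z_2)^2(z_1-\zeta^{-1}z_2)\qquad\text{and}\qquad(z_1-z_2)^2(z_1-\zeta^2z_2).$$
These cubics are coprime. So the strict transform of the net on the blow-up of $0$ is base point free, with self-intersection $12-9=3$. By Bertini, its general member is smooth, irreducible and transverse to the exceptional curve.

The general member of the net thus has one ordinary triple point and geometric genus $7-3=4$. Translation moves the triple point, so the family $\mathcal H$ of translates has dimension 4. Lemma 5 and §3 now give the converse statement in Theorem 1(2).

### Proof of Theorem 2(1)

Let $A$ be an abelian surface. The points of the Siegel half-space that give surfaces isogenous to $A$ are dense, because they contain an $\mathrm{Sp}_4(\mathbf Q)$-orbit.

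A general polarization of type $(1,2)$ has no fixed component [BL, §10.1]. So there is an isogeny $A'\to A$, where $A'$ carries such a polarization $L$.

The base scheme of the pencil $|L|$ has length 4. It is invariant under the group $K(L)\cong(\mathbf Z/2)^2$ of translations preserving $L$. So it consists of four reduced points differing by 2-torsion, and the general member is smooth of genus 3. The translates of the members form a three-dimensional family.

Apply Lemma 5 to $A'\xrightarrow{2}A'\to A$, and to its composite with $A\dashrightarrow\mathrm{Km}(A)$. We obtain maximal families of genus 3 whose general member has a point with four branches.

By the same density argument, $A$ is isogenous to the Jacobian of a smooth curve of genus 2. Multiplication by 2 identifies the six Weierstrass points of each translate of that curve, as in [DS, Example 4.14]. Lemma 5 gives a non-nodal maximal family of genus 2 on $\mathrm{Km}(A)$. ∎

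### Proof of Theorem 2(2)

The Fermat quartic is a cyclic quadruple cover of $\mathbf P^2$ branched along a smooth quartic curve. The preimage of a general tangent line of that curve is a plane quartic
$$w^4=u^2(u-a)(u-b),\qquad ab(a-b)\neq0 .$$
It is irreducible, being totally ramified over $u=a$. Its only singular point is a tacnode, so it has genus 1. These curves move in one dimension, so they are dense in a maximal family by (F1). ∎

### Proof of Theorem 2(3)

We use an Enriques involution of base change type, as in [HS]. Let $R$ be the rational elliptic surface
$$y^2=x^3+(t-1)^4x+t .$$
Its fibres over $t=0,1,\infty$ are smooth. The base change $t=s^2$ gives a K3 double cover $M\to R$, with covering involution $j$.

Let $P$ be the section $(x,y)=(0,s)$ of $M$, and let $\psi$ be translation by $3P$. Then $j\psi j=\psi^{-1}$, so $\epsilon=j\psi$ is an involution. On the fibres over $s=0,\infty$, the map $j$ is the identity and $P$ has order 2. Hence $\epsilon$ has no fixed point, and $X=M/\epsilon$ is an Enriques surface.

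Modulo $(s-1)^2$ the equation becomes $y^2=x^3+s^2$, on which $P$ is a flex. So $3P=0$ modulo $(s-1)^2$. Therefore $\psi$ fixes every point of the fibre $F$ over $s=1$, and $d\psi$ is the identity at those points.

Let $g\ge2$ be even. The surface $R$ has a birational morphism to the Hirzebruch surface $\mathbf F_1$. Pull back the base point free system of sections of $\mathbf F_1$ with self-intersection $g-1$. This gives a $g$-dimensional system on $R$ whose general member is smooth and rational, of degree $g+1$ on the elliptic fibres. Its preimage $C\subset M$ is smooth of genus $g$, and $\epsilon(C)=\psi^{-1}(C)$.

Suppose $\psi(C)=C$. Then $\psi|_C$ has finite order and fixes a point of $C\cap F$ with derivative 1, so it is the identity. This is impossible, because $\psi$ acts freely on a general fibre.

So $C$ and $\epsilon(C)$ are distinct, and they are tangent along $C\cap F$. Hence $C$ maps birationally onto a curve in $X$ with two tangent branches. These curves form a $g$-dimensional family, which is dense in a maximal one by (F1). ∎

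## 5. Classification in genus 4

It remains to prove the first assertion of Theorem 1(2). Assume that $g=4$ and that the general member is not nodal. By §3 there is a triple point $x$, with $D=p_1+p_2+p_3$ and $2D\sim K$.

We first show that the curves with a given triple point are the preimages of lines in a triple plane. We then identify this triple plane.

### 5.1. Adapted coordinates

A nonzero differential vanishing on $D+p_1$ has divisor $2D$. By (2), it follows that $(x_1,x_2,s_1,\kappa_1)$ are coordinates on $B$.

More generally, call coordinates $(x_1,x_2,\mu,r)$ *adapted* if $s_1$ and $\partial_r\kappa_1$ are independent of $r$. Fix such coordinates. Call a function on $B$ *basic* if it is independent of $r$. On basic functions a prime denotes $\partial_\mu$.

By (2), $\omega_{\partial_r}$ has divisor $2D$. So all $s_i$ are basic, and $\partial_r\kappa_i\neq0$. Put
$$\rho_v=\omega_v/\omega_{\partial_r},\qquad\lambda=\rho_{\partial_\mu}.$$
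The map $v\mapsto\rho_v$ identifies $T_bB$ with $H^0(2D)$. The functions $1,\lambda$ form a basis of $H^0(D)$. Near $p_i$,
$$\lambda=\ell_i/u+O(1),\qquad \ell_i=s_i'/\partial_r\kappa_i\ne0 .$$

Set $e_i=\ell_i(1,s_i)\in T_xX$. By (1) and the residue theorem for the forms $\lambda\omega_v$,
$$e_1+e_2+e_3=0.\tag{3}$$
Since $\ell_1$ and the $s_i$ are basic, all $\ell_i$ are basic. In particular $\partial_r\lambda$ is holomorphic near each $p_i$.

There is a unique vector field $T=T^z\partial_{x_1}+T^y\partial_{x_2}$ such that $\rho:=\rho_T$ is a monic quadratic polynomial in $\lambda$. It vanishes nowhere, and we also regard it as a vector in $T_xX$. Comparing the poles of $\rho$ and $\lambda^2$ gives
$$T^y-s_iT^z=\ell_is_i' .$$
So $T$ has basic coefficients, and $\sigma(e_i,T)\neq0$. Put $c_i=(T^z-\ell_i')/\ell_i$. Then
$$e_i'=T-c_ie_i,\qquad\text{and so by (3)}\qquad 3T=\sum c_ie_i.\tag{4}$$
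In particular the $c_i$ are nowhere all equal.

### 5.2. Commutation relations

Let $v$ be a combination of $\partial_{x_1},\partial_{x_2},\partial_\mu$ with basic coefficients. By (P1), $v-\rho_v\partial_r$ lifts to a unique vector field $L_v\in\ker d\Phi$ on $\mathcal C\setminus D$. In the coordinates $(z,b)$ near $p_i$, this lift is simply $v-\rho_v\partial_r$. We have
$$[L_{v_1},L_{v_2}]=L_{[v_1,v_2]}.\tag{5}$$
Indeed, the difference lies in $\ker d\Phi$ and projects to a multiple of $\partial_r$, so it vanishes by (P1).

Extend the prime notation by $f'=L_{\partial_\mu}f$. The function $\lambda'=\partial_\mu\lambda-\lambda\partial_r\lambda$ has at most simple poles along $D$. Hence
$$\lambda'=m_0+m_1\lambda,\qquad m_0,m_1\in\mathcal O(B).$$
So the ring $\mathcal P=\mathcal O(B)[\lambda]$ is stable under $f\mapsto f'$.

Put $w=\rho_{T'}$, $P=L_T\lambda$ and $N=L_{T'}\lambda$. Applying (5) for the pair $(\partial_\mu,T)$ to the function $r$ gives
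$$P=\rho'-w.\tag{6}$$
At $p_i$ we have
$$P/\lambda^2=T^z/\ell_i-\partial_r\lambda,\qquad m_1=\ell_i'/\ell_i-\partial_r\lambda .$$
So $(P/\lambda^2)(p_i)=c_i+m_1$. Since $P+w\in\mathcal P$,
$$c_i+(w/\lambda^2)(p_i)\ \text{ is independent of } i.\tag{7}$$

The $c_i$ are not all equal, so $w$ is not a rational function of $\lambda$ on any fibre. It follows that $T$ and $T'$ are independent. Write $T''=\alpha T'+\beta T$, with $\alpha,\beta$ basic.

**Lemma 6.** *There are adapted coordinates in which $\lambda'=0$. In such coordinates $T=\chi U$, where $\chi$ is a nowhere zero basic function and $U''=0$.*

*Proof.* Relation (5), applied to $r$ and to $\lambda$, gives three more identities:
$$N=w'-\alpha w-\beta\rho,\qquad N=P'-L_T(\lambda'),\qquad \alpha N+\beta P=N'-L_{T'}(\lambda').\tag{8}$$

We compute modulo the additive group $\mathcal P$. By (6), $P\equiv-w$, and so $L_T(\lambda')\equiv-m_1w$. Put $n=(m_1-\alpha)/2$. The first two identities in (8) give
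$$N\equiv nw,\qquad w'\equiv(n+\alpha)w .$$
Consequently
$$N'\equiv\big(\partial_\mu n-\tfrac12\lambda\,\partial_rm_1+n^2+n\alpha\big)w,$$
$$L_{T'}(\lambda')\equiv\big(-\partial_rm_0-\lambda\,\partial_rm_1+m_1n\big)w .$$
Since $1$ and $w$ are independent over $\mathcal P$, the third identity in (8) yields
$$\tfrac12\lambda\,\partial_rm_1+\partial_rm_0+\partial_\mu n+n^2-m_1n+\beta=0.\tag{9}$$
Thus $m_1$ is basic, and then $\partial_rm_0$ is basic.

Along an integral curve of $L_{\partial_\mu}$, the point $x$ is constant, $\mu'=1$ and $r'=-\lambda$. So
$$r''=m_1r'-m_0 .$$
By what we just proved, this is an inhomogeneous *linear* equation for $r$. Its solutions are $r_0+k_1r_1+k_2r_2$, where the $r_j$ are basic, $r_1\ne0$, and $k_1,k_2$ are constants.

The coordinates $\tilde\mu=r_2/r_1$ and $\tilde r=(r-r_0)/r_1$ are adapted. In them the integral curves project to the lines $\tilde r=k_1+k_2\tilde\mu$. The line field spanned by $L_{\partial_\mu}$ is $\ker d\Phi\cap\ker d(x\circ\pi)$, which does not depend on the coordinates. So the new function $\lambda=-d\tilde r/d\tilde\mu$ is constant along its integral curves.

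Repeat the constructions above in the new coordinates. Now $m_0=m_1=0$, and (9) reads $\beta=\alpha'/2-\alpha^2/4$. This says that $U=e^{-\frac12\int\alpha\,d\mu}\,T$ satisfies $U''=0$. ∎

From now on we use these coordinates. The surface $X$ contains at most countably many rational curves, and $x(B)$ is open. **We fix a value of $x$ lying on no rational curve of $X$.** Let $B_x$ be the fibre of $B$ over it. We may take $B_x$ convex in the coordinates $(\mu,r)$.

### 5.3. The three tangent directions

Define three distinct functions of $\mu$ by
$$W_i=\sigma(e_i,U')/\varepsilon_i,\qquad\text{where }\varepsilon_i=\sigma(e_i,U).$$
Put $\Pi_i=\prod_{j\ne i}(W_i-W_j)$ and $k=\sigma(U,U')\neq 0$.

By (1), $(w/\lambda^2)(p_i)=\sigma(e_i,T')/\sigma(e_i,T)=W_i+\chi'/\chi$. So (3), (4) and (7) give $3T=-\sum W_ie_i$. Pairing this with $U'$, and (3) with $U$ and $U'$, we get
$$\sum\varepsilon_i=\sum\varepsilon_iW_i=0,\qquad\sum\varepsilon_iW_i^2=-3\chi k .$$
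Hence $\varepsilon_i=-3\chi k/\Pi_i$.

By (4) and $U''=0$, we have $\sigma(e_i,e_i')=\chi\varepsilon_i$ and $W_i'=\chi k/\varepsilon_i-W_i^2$. Therefore
$$\sigma(e_i,e_i')\,\Pi_i\ \text{ is independent of } i,\tag{10}$$
$$W_i'=-W_i^2-\Pi_i/3.\tag{11}$$

Three distinct numbers are, after a translation, the roots of a cubic $\gamma^3+3a_4\gamma+3a_6$. The ratio $J=a_4^3/(4a_4^3+9a_6^2)$ is an affine invariant of the triple.

**Lemma 7.** *The function $J(W_1,W_2,W_3)$ is rational in $\mu$, and has triple poles at four distinct points of $\mathbf P^1$.*

*Proof.* Choose $q\ne0$ with $q'/q=\frac43\sum W_i$, and put $\gamma_i=qW_i-q'/4$. The $\gamma_i$ have sum zero, so they are the roots of some $\gamma^3+3a_4\gamma+3a_6$. Their power sums of degrees $2,3,4$ are $-6a_4$, $-9a_6$ and $18a_4^2$.

Equation (11) becomes
$$q\gamma_i'=-2\gamma_i^2+\tfrac12q'\gamma_i-a_4-\tfrac14qq''+\tfrac3{16}q'^2 .$$
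Multiply by $1$, $\gamma_i$ and $\gamma_i^2$ in turn, and sum over $i$. This gives
$$48a_4=4qq''-3q'^2,\qquad 6a_6=q'a_4-qa_4',\qquad qa_6'=4a_4^2+\tfrac32q'a_6.\tag{12}$$
The first two equations give $288a_6=6qq'q''-3q'^3-4q^2q'''$. The third then reduces to
$$2qq^{(4)}-2q'q'''+q''^2=0.\tag{13}$$
Differentiating gives $2qq^{(5)}=0$. So $q$ is a polynomial of degree at most 4.

Let $\Delta=4a_4^3+9a_6^2$. By (12), $q\Delta'=3q'\Delta$. So $\Delta=cq^3$, and $c\neq0$ because the $\gamma_i$ are distinct.

Suppose $\deg q\le2$. Then (13) gives $q''=0$, so $a_4,a_6,\Delta$ are constant. Hence $q$ is constant and $a_4=a_6=0$, which is absurd.

By (13), a multiple root of $q$ has multiplicity 3 or 4. At a triple root, $a_4$ and $a_6$ vanish to orders at least 4 and 6. Then $\Delta$ vanishes to order at least 12 rather than 9. A quadruple root gives $a_4=a_6=0$. Both are impossible.

So $q$ has degree 3 or 4, with simple roots. At each root, $a_4=-q'^2/16\ne0$, so $J=a_4^3/(cq^3)$ has a triple pole. If $\deg q=3$, then $\deg a_4=4$ and there is a fourth triple pole at $\infty$. ∎

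### 5.4. The triple plane

Consider the submersion
$$B_x\times\mathbf P^1\to\mathbf P^2,\qquad(\mu,r,\lambda)\mapsto[1:\lambda:r+\mu\lambda].$$
It maps each $\{b\}\times\mathbf P^1$ onto a line $l_b$. Its fibres are connected, and tangent to $\partial_\mu-\lambda\partial_r$.

Since $\lambda'=0$, the field $L_{\partial_\mu}$ lifts this vector field to $\mathcal C_x=\pi^{-1}(B_x)$. So the map $B_x\times\mathbf P^1\to\mathrm{Sym}^3X$ given by the fibres of $\lambda$ descends to a holomorphic map on the open set $\bigcup_b l_b\subset\mathbf P^2$. A meromorphic function on a connected neighbourhood of a line in $\mathbf P^2$ is rational [HM]. We thus obtain a rational map $\mathbf P^2\dashrightarrow\mathrm{Sym}^3X$.

The corresponding incidence surface in $\mathbf P^2\times X$ is the Zariski closure of the image of $\mathcal C_x$. So it is irreducible, of degree 3 over $\mathbf P^2$. Let $Y$ be the normalization of $\mathbf P^2$ in its function field. We have a finite flat map and a dominant rational map
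$$f:Y\to\mathbf P^2,\qquad h:Y\dashrightarrow X .$$

After shrinking $B_x$, each $f^{-1}(l_b)$ is smooth and irreducible, and avoids the singular points of $Y$ and the indeterminacy points of $h$. Then $\mathcal C_x$ is the family of the curves $f^{-1}(l_b)$, and $h$ restricts to $\varphi_b$ on $C_b=f^{-1}(l_b)$.

Let $E=f^*l_\infty$, where $l_\infty$ is the line at infinity. It cuts out $D$ on $C_b$. Every curve on $Y$ meets the ample curve $C_b$. Hence $E$ is reduced, and $h$ contracts each component of $E$ to $x$.

The form $\Omega|_{\mathcal C_x}$ is nonzero off $D$, and vanishes simply along $D$ by (2). So $\mathrm{div}(h^*\sigma)=E$, and
$$\omega_Y\cong f^*\mathcal O(1).$$

Duality now gives $f_*\mathcal O_Y\cong(f_*\mathcal O_Y)^\vee(-4)$. Since $\mathcal O$ is a summand, the Krull–Schmidt theorem forces
$$f_*\mathcal O_Y=\mathcal O\oplus\mathcal O(-2)\oplus\mathcal O(-4).$$
In particular
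$$\chi(\mathcal O_Y)=4,\qquad H^0(\omega_Y)=f^*H^0(\mathcal O(1)).\tag{14}$$

Let $\vartheta$ be a nonzero section of $f^*\mathcal O(2)$ with trace zero. The subsheaf of $f_*\mathcal O_Y$ generated by $1,\vartheta,\vartheta^2$ has the same rank and degree as $f_*\mathcal O_Y$, so the two are equal. Hence $Y$ is given by an equation
$$F=\vartheta^3+3A_4\vartheta+3A_6=0,$$
where $A_d$ is a ternary form of degree $d$.

Use the chart $[t:1:m]$ of $\mathbf P^2$, so that $t=1/\lambda$ and $m=\mu+rt$. There $\Theta=dt\wedge dm/F_\vartheta$ generates $\omega_Y$, and $h^*\sigma$ is a constant multiple of $t\Theta$.

Near the point $p_i\in E$ we have $h=x+te_i(m)+O(t^2)$. So
$$h^*\sigma=\big(\sigma(e_i,e_i')\,t+O(t^2)\big)\,dt\wedge dm .$$
Let $\vartheta_i$ be the value of $\vartheta$ at $p_i$. Comparing with (10), the products $\prod_{j\neq i}(\vartheta_i-\vartheta_j)$ are proportional to the $\Pi_i$. Taking reciprocals, the differences $\vartheta_j-\vartheta_k$ are proportional to the $W_j-W_k$. Thus on $l_\infty$,
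$$A_4^3/(4A_4^3+9A_6^2)=J(W_1,W_2,W_3).$$

The denominator is a binary form of degree 12. By Lemma 7 it has exactly four zeros, each triple, and $A_4\neq0$ at each of them. So the singular points of $E$ are four ordinary cusps $Q_1,\dots,Q_4$, lying over distinct points of $l_\infty$. The curve $E$ is connected and has arithmetic genus 4. It is therefore irreducible and rational.

**Lemma 8.** *Each $Q_i$ is a non-rational singular point of $Y$.*

*Proof.* Suppose $Q_i$ is a smooth point or a rational singular point. Take a resolution of $Y$ on which $h$ is a morphism. The fibre over $Q_i$ is a point or a connected union of rational curves, and it meets the strict transform of $E$. No rational curve passes through $x$, so this fibre maps to $x$. By normality, $h$ is a morphism near $Q_i$.

Since $h(E)=x$, we can write $h=x+t(h_1,h_2)$ with $h_1,h_2$ holomorphic. Then
$$h^*\sigma/t=dt\wedge(h_1dh_2-h_2dh_1)+t\,dh_1\wedge dh_2$$
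must generate $\omega_Y$ at $Q_i$.

However, $dt\wedge dm=F_\vartheta\Theta$ and $dt\wedge d\vartheta=-F_m\Theta$. The functions $t,F_\vartheta,F_m$ all vanish at the singular point $Q_i$ of $E$. So the displayed form is not a generator, a contradiction. ∎

### 5.5. Identification of the surface

We use standard facts on surfaces and their singularities [BHPV]. Let $\tilde Y\to Y$ be the minimal resolution, and let $\tilde E$ be the strict transform of $E$.

Since $h^*\sigma\ne0$, the surface $\tilde Y$ is not ruled, so $\chi(\mathcal O_{\tilde Y})\ge0$. By (14),
$$\chi(\mathcal O_{\tilde Y})=4-\sum_{Q\in\mathrm{Sing}\,Y}p_g(Q).$$
By Lemma 8, it follows that $\chi(\mathcal O_{\tilde Y})=0$ and that $p_g(Q_i)=1$ for each $i$.

A holomorphic 2-form on $\tilde Y$ gives a section of $\omega_Y$ that vanishes at each non-rational Gorenstein point $Q_i$. By (14), it is a multiple of the equation of $l_\infty$. So $p_g(\tilde Y)=1$, and $\tilde Y$ has irregularity 2.

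Let $S$ be the minimal model of $\tilde Y$. It is abelian or properly elliptic. In the second case the Euler number is zero, so every fibre has smooth elliptic reduction, and the base has genus at least 1. In both cases $S$ contains no rational curve. So $\tilde E$ is contracted to a point $o\in S$.

If all curves over $Q_i$ were rational, they would be contracted to a smooth point of $S$. Every divisor supported on them would then have $h^1(\mathcal O)=0$, and $Q_i$ would be rational. As $p_g(Q_i)=1$, exactly one curve over $Q_i$ is non-rational, and it has geometric genus 1.

The fibre over $Q_i$ is connected and meets $\tilde E$. So we obtain four distinct curves $G_1,\dots,G_4\subset S$ of geometric genus 1 passing through $o$.

Suppose $S$ is properly elliptic. If some $G_i$ dominated the base, its normalization would be étale over the base. The base would then be elliptic and there would be no multiple fibre. This would make $K_S$ numerically trivial, which is false. So all $G_i$ are fibres. But only one fibre passes through $o$.

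Hence $S$ is abelian. With $o$ as origin, the $G_i$ are elliptic subgroups.

Every $(-1)$-curve of $\tilde Y$ lies in the canonical divisor $\mathrm{div}(h^*\sigma)$. This divisor consists of $\tilde E$, with multiplicity 1, and of curves contracted in $Y$. The resolution is minimal, so $\tilde E$ is the only $(-1)$-curve. Having multiplicity 1, it is the curve created by the first blow-up of $o$. Hence $\tilde Y=\mathrm{Bl}_oS$.

The strict transforms $\tilde G_i$ are disjoint, so $G_i\cdot G_j=1$ for $i\ne j$. Thus $S=G_1\times G_2$, and $G_3$ is the graph of an isomorphism. We use it to identify the two factors.

Then $G_4$ is the graph of an automorphism $\eta$ such that $1-\eta$ is also an automorphism. So $|\eta|=|1-\eta|=1$, which gives $\eta=\zeta^{\pm1}$. After exchanging the factors if necessary,
$$(S,\{G_i\})\cong(A_0,\{\Gamma_i\}).$$

The pull-back of $l_\infty$ to $\tilde Y$ is $\tilde E+\sum n_i\tilde G_i$. It has degree 0 on each $\tilde G_i$, so all $n_i=1$. This is the class of the strict transform of the net of §4. By (14) its complete linear system has dimension 2, so it equals that net. The curves $C_b$ therefore belong to the net.

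Finally, $h:A_0\dashrightarrow X$ is defined at $o$, again because no rational curve passes through $x$. So it is defined along the image of $C_b$ in $A_0$, and $\varphi_b(C_b)$ belongs to the maximal family $h_*\mathcal H$. Since $B$ meets only one component, $V=h_*\mathcal H$. This completes the proof of Theorem 1. ∎
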